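\documentclass[11pt,oneside,reqno,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{quest}{Question}
\allowdisplaybreaks

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\hP{\widehat{\PP}}
\def\hE{\widehat{\EE}}
\def\Cl{\mathcal{C}}
\def\Bl{\mathcal{B}}
\def\Ml{\mathcal{M}}
\def\Nl{\mathcal{N}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\lr{\leftrightarrow}
\def\nlr{\nleftrightarrow}

\title{Percolation is not mean-field below six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for Bernoulli percolation in dimensions 3, 4 and 5 the susceptibility is not $O(1/(p_c-p))$, the tail of the critical cluster is not $O(n^{-1/2})$, and the triangle condition fails. We do not assume that any critical exponent exists. The main step is that, in every dimension, the mean-field bound on the susceptibility forces clusters to spread at most diffusively.
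\end{abstract}

\maketitle

\section{Introduction}

Perform bond percolation on $\ZZ^d$ with parameter $p$ (the notation is collected in \S\ref{sec:prelim}), let $\Cl_p$ be the cluster of the origin and let $p_c$ be the critical probability. For decades the first question about this model was whether $\Cl_{p_c}$ is almost surely finite. Kozma and Nitzan \cite{KN} reduced this question to an inequality for finite graphs, and their inequality was proved in 2026 \cite{Ant,OAI}; see \cite{BR,Gou} for expositions. So the phase transition is continuous in every dimension $d\ge2$.

The next question is what kind of continuous transition it is. Denote
\[
\chi(p)\coloneqq\EE|\Cl_p|,\qquad \tau(x)\coloneqq\PP(x\in\Cl_{p_c}).
\]
It is expected that $\chi(p)\approx(p_c-p)^{-\gamma}$ and $\PP(|\Cl_{p_c}|\ge n)\approx n^{-1/\delta}$ for some exponents $\gamma$ and $\delta$. On a tree $\gamma=1$ and $\delta=2$. These are the \emph{mean-field} values, and they hold as lower bounds in every dimension \cite[chapter 10]{Gri}. A prediction going back to Toulouse \cite{Tou} is that they are correct for $d>6$ and wrong for $d<6$. Here is what is known about it.

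\begin{enumerate}[1),leftmargin=*]
\item The mean-field values are correct, up to bounded factors, under the \emph{triangle condition}
\[
\nabla\coloneqq\sum_{x,y}\tau(x)\tau(y-x)\tau(y)<\infty,
\]
see \cite{AN,BA}. The condition is conjectured to hold exactly when $d>6$. It has been verified for sufficiently spread-out lattices with $d>6$ \cite{HS} and for the usual lattice with $d\ge11$ \cite{FvdH}.
\item For $d=2$ the mean-field values are wrong \cite{KZ}. The proof is planar.
\item Chayes and Chayes \cite{CC} and Tasaki \cite{Tas} showed that for $d<6$ the critical exponents cannot \emph{all} take their mean-field values. The contradiction always involves an exponent measuring distances, such as the correlation length exponent $\nu$. It does not exclude $\gamma=1$ and $\delta=2$.
\item For long-range percolation much more is known, see \cite{H25}. In particular, with sufficiently long edges one can have $\gamma=1$ and $\delta=2$ in every dimension \cite{HHS}. So the obstacle in 3) is a real one.
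\end{enumerate}

In this paper we show that the mean-field laws fail in the remaining dimensions below six. The result holds for the usual lattice and for all the spread-out lattices.

\begin{thm}\label{thm:main}
Let $2\le d\le5$. Then
\[
\limsup_{p\uparrow p_c}\,(p_c-p)\chi(p)=\infty,\qquad
\limsup_{n\to\infty}\sqrt n\,\PP(|\Cl_{p_c}|\ge n)=\infty,\qquad
\nabla=\infty .
\]
\end{thm}

Thus, if $\gamma$ or $\delta$ exists in the sense in which it is known to exist in high dimensions, namely up to bounded factors, then $\gamma>1$ or $\delta>2$, respectively. We do not obtain an unconditional improvement by a power, and we do not treat $d=6$; see \S\ref{sec:misc}. For $d=3$ the divergence of $\nabla$ is an easy consequence of the classical bound $\sum_{|x|\le R}\tau(x)\ge cR$. To the best of our knowledge all the other assertions are new for $3\le d\le5$. For the Ising model, the analogous divergence of the bubble diagram in $d=3,4$ was proved in \cite{DP} using reflection positivity.

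Theorem \ref{thm:main} is proved by contradiction. We assume that for some constant $W$,
\begin{equation}\label{eq:MF}
\chi(p)\le\frac{W}{p_c-p}\qquad\forall p<p_c,\tag{MF}
\end{equation}
and derive the missing information about distances. Let $\xi(p)$ be the correlation length, defined in \S\ref{sec:xi} by an exponential moment.

\begin{thm}\label{thm:xi}
Let $d\ge2$. If \eqref{eq:MF} holds then $\xi(p)\le(p_c-p)^{-1/2-o(1)}$ as $p\uparrow p_c$.
\end{thm}

In particular the triangle condition by itself implies $\nu\le\frac12$. Earlier proofs of this bound, starting with \cite{Hara}, are perturbative.

The idea behind theorem \ref{thm:xi} is the following. For $q<p$, a $p$-cluster consists of $q$-clusters glued together. If large $q$-clusters touch each other only slightly, then the gluing resembles a branching process whose types are the $q$-clusters. We know almost nothing about the offspring kernel of this process, except that it is \emph{symmetric}. That is enough, because a symmetric kernel cannot transport mass faster than diffusively.

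In \S\ref{sec:touch} we show that \eqref{eq:MF} forces large clusters to touch only slightly at most scales. In \S\ref{sec:xi} we carry out the argument just sketched and prove both theorems. Finally, \S\ref{sec:misc} has a corollary and some questions. We use neither the Kozma--Nitzan inequality nor the lace expansion.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Fix a finite set $\Nl\subset\ZZ^d\setminus\{0\}$ which contains the unit vectors and is invariant under permutations and sign changes of the coordinates. We write $x\sim y$, and say that $\{x,y\}$ is an edge, if $x-y\in\Nl$. Let $\ell\coloneqq\max_{x\in\Nl}|x_1|$, where $x_1$ is the first coordinate of $x$. For a finite set of vertices $A$ we denote by $\partial A$ the set of edges with exactly one endpoint in $A$. For $f\in\partial A$ the other endpoint is denoted by $f^+$.

The edges carry independent labels, uniform on $[0,1]$, and an edge is $p$-open if its label is at most $p$. The cluster $\Cl_p(x)$ is the set of vertices joined to $x$ by a $p$-open path, and $\Cl_p=\Cl_p(0)$. We denote by $\Cl_p^A(x)$ the cluster of $x$ after the vertices of $A$ have been deleted; it is empty if $x\in A$. Let
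\[
\tau_p(x,y)=\tau_p(y-x)\coloneqq\PP(y\in\Cl_p(x)),\qquad \eps_p\coloneqq p_c-p.
\]
We write $\EE(X;E)$ for $\EE(X\one_E)$, and $*$ for convolution on $\ZZ^d$.

The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $d$, $\Nl$ and $W$. The letters $c$ and $C$ denote positive constants of the same kind. If the constant may also depend on a parameter $K$, we write $\lesssim_K$. Except in lemma \ref{lem:budget}, all percolation parameters are in $[\frac12p_c,p_c]$.

\subsection{Standard tools}
We use the FKG and BK inequalities freely; see \cite[chapter 2]{Gri}. By FKG, replacing an argument of $\tau_p$ or of $\tau_p*\tau_p$ by one of its neighbours changes the value by a bounded factor. We will usually do so without comment. Conditioned on $\Cl_p(x)=A$, the edges disjoint from $A$ retain their law, so any other cluster is stochastically dominated by an unconditioned one.

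By \emph{mass transport} we mean the following consequence of translation invariance: the expectation of a translation covariant quantity does not change if the origin is moved to a uniformly chosen vertex of its finite cluster.

From \cite{AN} we take the bound $\chi(p)\gtrsim1/\eps_p$ and the tree-graph inequalities
\begin{equation}\label{eq:tree}
\EE(|\Cl_p|;x\in\Cl_p)\le\chi(p)\,(\tau_p*\tau_p)(x),\qquad \EE|\Cl_p|^k\lesssim_k\chi(p)^{2k-1}.
\end{equation}
We also need two results of Hutchcroft. They are the case $\delta=2$ of \cite[theorem 1.1]{H20} and of \cite[theorem 2.1]{H21}.

\begin{thm*}[Hutchcroft]
Assume that $\sup_n\sqrt n\,\PP(|\Cl_{p_c}|\ge n)<\infty$. Then \eqref{eq:MF} holds for some $W$. Further, there is a constant $C$, depending only on this supremum, such that $\sum_{x\in S}\tau(x)\le C|S|^{1/3}$ for every finite $S\subset\ZZ^d$.
\end{thm*}

\subsection{First consequences of (MF)}
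From here until the end of the proof of theorem \ref{thm:xi} we assume \eqref{eq:MF}. Thus $\chi(p)$ is comparable to $1/\eps_p$. For $a>0$ denote $\tau^{>a}\coloneqq\tau\one\{\tau>a\}$ and $\tau^{\le a}\coloneqq\tau-\tau^{>a}$.

\begin{lem}\label{lem:apriori}
Let $p<p_c$ and $\eps=\eps_p$. Then
\begin{enumerate}[(i)]
\item $\EE(|\Cl_{p_c}|\wedge n)\lesssim\sqrt n$ for all $n>0$;
\item $\sum_{x\in S}\tau(x)\lesssim|S|^{1/3}$ for all finite $S$;
\item $\|\tau^{>a}\|_{4/3}\lesssim a^{-1/8}$, $\;\|\tau_p\|_{4/3}\lesssim\eps^{-1/4}$ and $\|\tau_p\|_{10/7}\lesssim\eps^{-1/10}$;
\item $(\tau*\tau*\tau_p*\tau_p)(0)\lesssim1/\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Clause (i) follows from an argument of Newman \cite{N86}. We may assume that $n$ is a large integer. The variable $Y=|\Cl_p|\wedge n$ is determined by an exploration revealing at most $|\Nl|Y$ edges. Let $Z$ be the sum of $\one\{f\text{ is open}\}-p$ over the revealed edges $f$. Then $\EE Z^2\lesssim\EE Y$, so
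\[
\frac{d}{dp}\EE Y=\frac{\EE(YZ)}{p(1-p)}\lesssim(\EE Y^2\cdot\EE Y)^{1/2}\le\sqrt n\,\EE Y .
\]
Integrating from $p_c-n^{-1/2}$ to $p_c$ gives $\EE(|\Cl_{p_c}|\wedge n)\lesssim\chi(p_c-n^{-1/2})\lesssim\sqrt n$. Clause (ii) now follows from Hutchcroft's theorem.

By (ii) we have $|\{x:\tau(x)>a\}|\lesssim a^{-3/2}$. Summing over dyadic values of $\tau$ gives
\[
\|\tau^{\le a}\|_2^2\lesssim a^{1/2},\qquad \|\tau^{>a}\|_b^b\lesssim a^{b-3/2}\quad\text{for }b\in\{1,\tfrac43,\tfrac{10}7\}.
\]
Since $\tau_p\le\tau$, we also have $\|\tau_p\|_b^b\le a^{b-1}\chi(p)+\|\tau^{>a}\|_b^b$. Taking $a=\eps^2$ here proves (iii).

For (iv), split both copies of $\tau$ at $a=\eps^2$. By Young's inequality,
\begin{equation}\label{eq:young}
\|f_1*f_2*f_3*f_4\|_\infty\le\prod_i\|f_i\|_{4/3}.
\end{equation}
This bounds the term with two copies of $\tau^{>a}$ by $C/\eps$. The other terms are at most $a\|\tau^{>a}\|_1\chi(p)^2\lesssim1/\eps$ and $\|\tau^{\le a}\|_2^2\chi(p)^2\lesssim1/\eps$.
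\end{proof}

\section{Large clusters touch only slightly}\label{sec:touch}

Let $t<p_c$ and let $e$ be a neighbour of 0. Denote $A_t=\Cl_t(0)$ and $A_t'=\Cl_t(e)$. Let $T_t$ be the number of edges between $A_t$ and $A'_t$ if these clusters are different, and let $T_t=0$ otherwise. For $\alpha>0$ define
\[
G(t,\alpha)\coloneqq\frac1{\eps_t}\sum_{e\sim0}\EE\big(T_t;\,|A_t|,|A_t'|\ge\alpha\eps_t^{-2}\big).
\]
To understand the normalisation, note that the two clusters should be different and large with probability of order $\eps_t^2$. So $G$ measures the typical value of $\eps_tT_t$, which is roughly the chance that they merge when $t$ is increased by $\eps_t$.

We say that the parameter $p(j)\coloneqq p_c(1-\exp(-j))$ has \emph{level} $j$. The goal of this section is the following.

\begin{thm}\label{thm:touch}
Assume \eqref{eq:MF}. Then for every $\alpha>0$,
\[
\lim_{n\to\infty}\frac1n\int_1^nG(p(j),\alpha)\,dj=0 .
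\]
\end{thm}

We first prove a version in which a cluster is weighted not by its size but by its expected size at a later parameter. Let $t\le u<p_c$ and let $A$ be a finite set. Open the edges of $\partial A$ with probability $(u-t)/(1-t)$ and the edges disjoint from $A$ with probability $u$. Let $M_{t,u}(A)$ be the expected number of vertices which are in $A$ or are connected to it. Thus $M_{t,u}(\Cl_t)=\EE(|\Cl_u|\mid\Cl_t)$. Denote
\[
\psi_{t,u}(A)\coloneqq\frac{M_{t,u}(A)}{\chi(u)}.
\]

\begin{lem}\label{lem:budget}
For every $u,u'<p_c$ and every $e\sim0$,
\[
\int_0^{u\wedge u'}\EE\big(T_t\,\psi_{t,u}(A_t)\,\psi_{t,u'}(A'_t)\big)\,dt\le1 .
\]
\end{lem}

\begin{proof}
By Fatou's lemma it is enough to work in a finite box, with $M$ defined in that box. Let
\[
F(t)\coloneqq\EE\big(M_{t,u}(A_t)M_{t,u'}(A'_t);A_t\ne A'_t\big).
\]
Then $F\ge0$ and $F(0)\le\chi(u)\chi(u')$. Hence it suffices to show that
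\begin{equation}\label{eq:Fprime}
F'(t)\le-\EE\big(T_t\,M_{t,u}(A_t)M_{t,u'}(A'_t)\big).
\end{equation}

The pair $(A_t,A'_t)$, killed when the clusters merge, is a Markov chain with finitely many states. In the state $(A,A')$ every edge of $\partial A\cup\partial A'$ opens at rate $1/(1-t)$. An edge between $A$ and $A'$ kills the chain. Any other edge $f\in\partial A$ replaces $A$ by $A\cup B_f$, where $B_f$ has the law of $\Cl_t^{A\cup A'}(f^+)$. The same holds with $A$ and $A'$ exchanged.

Let $M_{t,u}(A;f)$ be defined like $M_{t,u}(A)$ but with the edge $f\in\partial A$ forced to be open. By Russo's formula,
\begin{equation}\label{eq:russo}
\frac{\partial}{\partial t}M_{t,u}(A)=-\frac1{1-t}\sum_{f\in\partial A}\big(M_{t,u}(A;f)-M_{t,u}(A)\big),
\end{equation}
and every summand is nonnegative. We claim that for $f\in\partial A$ with $f^+\notin A'$,
\begin{equation}\label{eq:jump}
\EE M_{t,u}(A\cup B_f)\le M_{t,u}(A;f).
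\end{equation}
To see this, realise the edges disjoint from $A$ by labels in the definition of $M_{t,u}(A;f)$, and condition on $B_f$. The edges from $B_f$ to $A'$ are then open with probability $u\ge(u-t)/(1-t)$. All the other edges which have an endpoint outside $A\cup B_f$ have exactly the law appearing in the definition of $M_{t,u}(A\cup B_f)$. This gives \eqref{eq:jump}.

By \eqref{eq:russo} and \eqref{eq:jump}, the jumps of $A$ and the time derivative of $M_{t,u}(A)$ together make a nonpositive contribution to $F'$. The same is true for $A'$. What remains is the killing, whose rate is $T_t/(1-t)\ge T_t$. This proves \eqref{eq:Fprime}.
\end{proof}

To deduce theorem \ref{thm:touch} we need to know that $\psi$ is not too small for most large clusters. This is not obvious, because a large cluster might shield itself from all long paths. The next lemma says that if this happens, then the shielding is already visible on a smaller scale.

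Denote
\[
h_{t,u}(A)\coloneqq\frac{\psi_{t,u}(A)}{\eps_t|A|},\qquad
w_A(x)\coloneqq\frac1{\chi(u)}\sum_{y\sim x}\EE|\Cl_u^A(y)|\quad(x\in A),
\]
and let $\bar w(A)$ be the average of $w_A$ over $A$. Clearly $w_A\le|\Nl|$. A union bound over $\partial A$ gives
\begin{equation}\label{eq:hupper}
\frac1{\eps_t\chi(u)}\le h_{t,u}(A)\lesssim\frac1{\eps_t\chi(u)}+\bar w(A)\lesssim1 .
\end{equation}
Let $\hP_t$ be the size-biased measure, namely $\hE_t(X)\coloneqq\EE(|\Cl_t|X)/\chi(t)$. Below, $\Bl$ denotes a translation invariant family of finite sets, and also the event $\Cl_t\in\Bl$.

\begin{lem}\label{lem:transfer}
Let $r<t<u<p_c$ with $\eps_u\le\frac12\eps_t$. Then for every $\Bl$ and every $\Lambda\ge2$,
\[
\hE_t\big(h_{r,u}(\Cl_r);\Bl\big)\lesssim\frac{\eps_r}{\eps_t}\Lambda^{-1/8}+\Lambda^5\,\hE_t\big(h_{t,u}(\Cl_t);\Bl\big).
\]
\end{lem}

The proof is a last-intersection decomposition, in the spirit of \cite{Law} and \cite{H22}.

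\begin{proof}[Proof, Step I]
Write $\eps=\eps_t$. Let $x\in B\subseteq A$ and $y\sim x$. A path starting at $y$ which avoids $B$ either avoids $A$, or has a last vertex $z$ in $A$, and then $z\in A\setminus B$. By BK,
\[
\EE|\Cl_u^B(y)|\le\EE|\Cl_u^A(y)|+\sum_{z\in A\setminus B}\tau(y,z)\big(1+\chi(u)w_A(z)\big).
\]
Sum this over $y$, and split $\tau$ at $a=\Lambda\eps^2$. We get
\[
w_B(x)\lesssim w_A(x)+a|A|\Big(\frac1{\chi(u)}+\bar w(A)\Big)+\sum_{z\in A\setminus B}\tau^{>a}(z-x).
\]
Apply this with $A=\Cl_t$ and $B=\Cl_r(x)$, and average over $x\in A$. The average of the left-hand side equals the average of $\bar w(\Cl_r(x))$.

By \eqref{eq:tree} we have $\hP_t(|\Cl_t|>\Lambda\eps^{-2})\lesssim1/\Lambda$, and outside this event $a|A|\le\Lambda^2$. Also $1/(\eps_r\chi(u))$ and $1/\chi(u)$ are both at most $h_{t,u}(\Cl_t)$. So \eqref{eq:hupper} and mass transport give
\begin{multline}\label{eq:stepI}
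\hE_t\big(h_{r,u}(\Cl_r);\Bl\big)\lesssim\frac1\Lambda+\Lambda^2\,\hE_t\big(\bar w(\Cl_t)+h_{t,u}(\Cl_t);\Bl\big)\\
+\sum_z\tau^{>a}(z)\,\hP_t(z\in\Cl_t\setminus\Cl_r).
\end{multline}

To bound the last sum, realise the $t$-open edges as the union of the $r$-open edges and an independent percolation whose parameter is $\lesssim\eps_r$. If $z\in\Cl_t\setminus\Cl_r$ and $y\in\Cl_t$, then there is a simple open path from 0 to $z$ which uses an edge of the second percolation, and there is a disjoint open path from $y$ to it. By BK, summing over $y$,
\[
\hP_t(z\in\Cl_t\setminus\Cl_r)\lesssim\eps_r\,(\tau_t*\tau_t*\tau_t)(z).
\]
By \eqref{eq:young} and lemma \ref{lem:apriori}(iii), the last sum in \eqref{eq:stepI} is therefore
\[
\lesssim\eps_r\,a^{-1/8}\eps^{-3/4}=\frac{\eps_r}{\eps}\Lambda^{-1/8}.
\]

\textit{Step II.} It remains to replace $\bar w$ by $h$. Let $\sigma=\eps/\Lambda^3$, and note that $\sigma\le(u-t)/(1-t)$. In the definition of $M_{t,u}(A)$, a cluster of the complement of $A$ which has $k$ edges to $A$ is attached to $A$ with probability at least $1-(1-\sigma)^k\ge\sigma k-\sigma^2k^2$. Hence
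\[
M_{t,u}(A)\ge\sigma\sum_{f\in\partial A}\EE|\Cl_u^A(f^+)|-\sigma^2\sum_{f,g\in\partial A}\EE\big(|\Cl_u^A(f^+)|;g^+\in\Cl_u^A(f^+)\big).
\]
The first sum is $\chi(u)|A|\bar w(A)$. Bounding the second by \eqref{eq:tree} and rearranging, we get
\[
\bar w(A)\lesssim\Lambda^3h_{t,u}(A)+\frac{\sigma}{|A|}\sum_{x,z\in A}(\tau*\tau)(z-x).
\]
Take $A=\Cl_t$. By mass transport, \eqref{eq:tree} and lemma \ref{lem:apriori}(iv), the $\hE_t$-expectation of the last term is at most $\sigma\,(\tau*\tau*\tau_t*\tau_t)(0)\lesssim\Lambda^{-3}$. Inserting this into \eqref{eq:stepI} proves the lemma.
\end{proof}

We also need to know that a rare family of clusters contributes little to $G$.

\begin{lem}\label{lem:ui}
For every $t<p_c$, $e\sim0$ and $\Bl$,
\[
\EE\big(T_t|A_t||A_t'|;A_t\in\Bl\big)\lesssim\eps_t^{-3}\,\hP_t(\Bl)^{1/6},
\]
and the same holds with $A'_t\in\Bl$ in place of $A_t\in\Bl$. In particular $G(t,\alpha)\lesssim\alpha^{-2}$.
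\end{lem}

\begin{proof}
Write $\eps=\eps_t$, $g=\tau_t*\tau_t$ and $b(x)=\EE(|A_t|;x\in A_t,A_t\in\Bl)$. Write $T_t$ as a sum over edges, condition on $A_t$ and apply \eqref{eq:tree} to $A'_t$. This bounds the expectation in the lemma by $C\chi(t)\sum_xb(x)g(x)$.

By Young's inequality $\|g\|_{5/2}\le\|\tau_t\|_{10/7}^2\lesssim\eps^{-1/5}$. Since $b\le\chi(t)g$, we also get $\|b\|_{5/2}\lesssim\eps^{-6/5}$. By Cauchy--Schwarz and \eqref{eq:tree},
\[
\|b\|_1=\EE(|A_t|^2;\Bl)\le\big(\EE|A_t|^3\cdot\EE(|A_t|;\Bl)\big)^{1/2}\lesssim\eps^{-3}\,\hP_t(\Bl)^{1/2}.
\]
H\"older's inequality now gives
\[
\sum_xb(x)g(x)\le\|b\|_1^{1/3}\|b\|_{5/2}^{2/3}\|g\|_{5/2}\lesssim\eps^{-2}\,\hP_t(\Bl)^{1/6},
\]
as needed. The claim for $A'_t$ follows by translating by $-e$. For the last claim, take $\Bl$ to be the family of all finite sets.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:touch}, Step I]
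In this proof we name parameters by their levels. Thus $\psi_{j,u}$ stands for $\psi_{p(j),p(u)}$, and so on. Since $dp=\eps_j\,dj$, lemma \ref{lem:budget} acquires a factor $\eps_t$ in the integrand.

Fix an integer $I\ge2$. We choose numbers $L_1<\dots<L_I$ inductively, starting with $L_1=1$. Given $L_i$, lemma \ref{lem:transfer} allows us to find $\lambda_i>0$ with the following property. Let $t\in[j+L_i,j+2L_i]$, and let $\mu$ be a measure on $[t+1,\infty)$ of total mass at most $I$. Then
\begin{equation}\label{eq:lambda}
\int h_{t,u}\,d\mu(u)<\lambda_i\text{ on }\Bl\quad\implies\quad
\hE_t\Big(\int h_{j,u}(\Cl_j)\,d\mu(u);\Bl\Big)\le\frac1I .
\end{equation}
Indeed, the expectation is $\lesssim I\exp(2L_i)\Lambda^{-1/8}+\Lambda^5\lambda_i$, so we choose first $\Lambda$ and then $\lambda_i$. Now let $L_{i+1}\coloneqq\max\{8L_i,I^3\lambda_i^{-2}\}$.

\textit{Step II.} We next find an $i$ for which shielding on the smaller scale is rare. For $j\ge1$ and $i\le I$ define
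\[
h^i_j\coloneqq\frac1{L_i}\int_{j+L_i}^{j+2L_i}h_{j,u}\,du,\qquad H^i_j\coloneqq\sum_{k=i+1}^Ih^k_j,
\]
and
\[
b_i(j,t)\coloneqq\hP_t\big(H^i_j(\Cl_j)<1\big),\qquad b_i(j)\coloneqq\frac1{L_i}\int_{j+L_i}^{j+2L_i}b_i(j,t)\,dt .
\]
The law of $\Cl_j$ under $\hP_t$ has density $\psi_{j,t}$ with respect to its law under $\PP$. Therefore
\[
b_i(j)=\EE\big(\eps_j|\Cl_j|\,h^i_j(\Cl_j);\,H^i_j(\Cl_j)<1\big).
\]
For a given finite set, let $i_0$ be the first index with $H_j^{i_0}<1$. Then, by \eqref{eq:hupper},
\[
\sum_{i=1}^Ih^i_j\one\{H^i_j<1\}=h^{i_0}_j+H^{i_0}_j\lesssim1 .
\]
Since $\eps_j\chi(j)\le W$, we conclude that $\sum_ib_i(j)\lesssim1$ for every $j$. So for every $n$ there is an $i<I$ with
\begin{equation}\label{eq:goodi}
\int_1^nb_i(j)\,dj\lesssim\frac nI .
\end{equation}

\textit{Step III.} Fix this $i$, and consider an interval of levels $J=[j_0,j_0+\frac12L_{i+1}]$. Let $\mu_J$ be the sum, over $k>i$, of $1/L_k$ times the Lebesgue measure on $[j_0+L_k,j_0+3L_k]$. Its total mass is at most $2I$. Denote
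\[
\psi_t^J\coloneqq\int\psi_{t,u}\,d\mu_J(u),\qquad \Bl_t\coloneqq\{A:\psi^J_t(A)<\lambda_i\eps_t|A|\}.
\]
Let $j\in J$ and $t\in[j+L_i,j+2L_i]$. Then $\mu_J$ is supported on $[t+1,\infty)$. It also dominates the measure which defines $H^i_j$, whose mass is at most $I$. Applying \eqref{eq:lambda} to the latter measure gives
\[
\hP_t(\Bl_t)\le b_i(j,t)+\hE_t\big(H^i_j(\Cl_j);\Bl_t\big)\le b_i(j,t)+\frac1I .
\]
A cluster of size at least $\alpha\eps_t^{-2}$ which is not in $\Bl_t$ has $\psi_t^J\ge\lambda_i\alpha/\eps_t$. Using lemma \ref{lem:ui} for the clusters which are in $\Bl_t$, we get
\[
\alpha^2G(t,\alpha)\lesssim\Big(b_i(j,t)+\frac1I\Big)^{1/6}+\frac1{\lambda_i^2}\sum_{e\sim0}\eps_t\,\EE\big(T_t\,\psi^J_t(A_t)\psi_t^J(A'_t)\big).
\]
By lemma \ref{lem:budget}, the integral of the last sum over $t\le j_0+L_{i+1}$ is $\lesssim I^2$. So when we average over $j\in J$ and $t\in[j+L_i,j+2L_i]$, the last term contributes $\lesssim I^2/(\lambda_i^2L_{i+1})\le1/I$.

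Finally, fill $[1,n]$ with such intervals $J$, average over them, and use \eqref{eq:goodi} and Jensen's inequality. Since $G$ is bounded, the leftover interval and the shift from $j$ to $t$ are negligible as $n\to\infty$. We get
\[
\limsup_{n\to\infty}\frac1n\int_1^nG(j,\alpha)\,dj\lesssim\alpha^{-2}I^{-1/6}.
\]
As $I$ was arbitrary, the theorem is proved.
\end{proof}

\section{The correlation length}\label{sec:xi}

For $p<p_c$ let $\xi(p)$ be the smallest $R\ge\ell$ such that
\[
\sum_x\tau_p(x)\exp(x_1/R)\le2\chi(p).
\]
It is finite because $\tau_p$ decays exponentially \cite[chapter 6]{Gri}. By the symmetry $x\mapsto-x$ the inequality also holds for all $R\ge\xi(p)$, and
\begin{equation}\label{eq:tail}
\sum_{|x_1|>\rho}\tau_p(x)\le4\chi(p)\exp(-\rho/\xi(p)).
\end{equation}
By Jensen's inequality, for $R\ge\ell$ and $B\ge2$,
\begin{equation}\label{eq:jensen}
\sum_x\tau_p(x)\exp(x_1/R)\le B\chi(p)\quad\implies\quad\xi(p)\le R\log_2B .
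\end{equation}

In the next two lemmas $K$ is a large number and $q<p<p_c$ satisfy $\eps_q=K\eps_p$. We realise the $p$-open edges as the union of the configuration $\omega_q$ of $q$-open edges and an independent percolation with parameter $s=(p-q)/(1-q)$. Edges open in the latter are called \emph{new}, and the clusters of $\omega_q$ are called \emph{blobs}. Note that
\[
s\lesssim\eps_q,\qquad s\chi(q)\lesssim1,\qquad s\chi(p)\lesssim K .
\]

We first show that a weak bound on the tail of $\tau_p$ is enough to bound $\xi(p)$.

\begin{lem}\label{lem:restart}
There is a constant $c_0>0$, not depending on $K$, such that if $\rho\ge2\xi(q)$ and
\begin{equation}\label{eq:criterion}
\sum_{|x_1|>\rho}\tau_p(x)\le c_0K^{-2}\chi(p),
\end{equation}
then $\xi(p)\lesssim\rho$.
\end{lem}

\begin{proof}
Let $g(y)$ be the probability that there is a simple open path from 0 to $y$ in which every new edge starts at a vertex $v$ with $|v_1|\le\rho$. Cutting the path at its last new edge and using BK gives
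\[
g(y)\le\tau_q(y)+s\sum_{|v_1|\le\rho}\,\sum_{v'\sim v}\tau_p(v)\tau_q(v',y).
\]
Since $\rho\ge2\xi(q)$, it follows that
\begin{equation}\label{eq:gmoment}
\sum_yg(y)\exp(2y_1/\rho)\lesssim\chi(q)+s\chi(p)\chi(q)\lesssim\chi(p).
\end{equation}
As $g\le\tau_p$, Cauchy--Schwarz and \eqref{eq:criterion} give
\[
\kappa\coloneqq s\sum_{|y_1|>\rho}\,\sum_{y'\sim y}g(y)\exp(y'_1/\rho)\lesssim s\chi(p)\frac{\sqrt{c_0}}K\lesssim\sqrt{c_0}.
\]
Choose $c_0$ so that $\kappa\le\frac12$.

Now take any simple open path from 0 to $x$. Cut it at the first new edge which starts at a vertex $y$ with $|y_1|>\rho$. Repeat this with the rest of the path, measuring the first coordinate from its new starting point, and so on. By BK and \eqref{eq:gmoment},
\[
\sum_x\tau_p(x)\exp(x_1/\rho)\le\sum_{k\ge0}\kappa^k\sum_yg(y)\exp(y_1/\rho)\lesssim\chi(p).
\]
The lemma follows from \eqref{eq:jensen}.
\end{proof}

We come to the main lemma. Let $j$ be the level of $q$, and denote
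\[
\Gamma(q)\coloneqq\int_j^{j+\log K}G(p(j'),K^{-12})\,dj' .
\]

\begin{lem}\label{lem:window}
For every sufficiently large $K$ there is an $\eta(K)>0$, not depending on $q$, such that the following hold.
\begin{enumerate}[(i)]
\item $\xi(p)\lesssim_K\xi(q)$.
\item If $\Gamma(q)\le\eta(K)$ then $\xi(p)\lesssim\sqrt K(\log K)^5\,\xi(q)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof, Step I]
Write $\eps=\eps_q$, and let
\[
n\coloneqq\lceil K\log^2K\rceil,\qquad r\coloneqq\xi(q)\log^2K,\qquad\alpha\coloneqq K^{-10}.
\]
For every $x\in\Cl_p$ choose a simple open path from 0 to $x$ with the smallest possible number of new edges, and denote this number by $N(x)$. By minimality, the path passes through $N(x)+1$ distinct blobs.

The \emph{mass} of a property of vertices is the expected number of $x\in\Cl_p$ having it. We call a property \emph{negligible} if its mass is $\lesssim K^{-3}\chi(p)$. For $K$ large, \eqref{eq:criterion} holds as soon as $\{|x_1|>\rho\}$ is negligible.

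Choosing $k$ of the new edges of the path and using BK gives
\[
\EE\sum_{x\in\Cl_p}\binom{N(x)}k\le\chi(p)\big(|\Nl|s\chi(p)\big)^k\le\chi(p)(CK)^k .
\]
Hence $\EE\sum_{x\in\Cl_p}(1+c/K)^{N(x)}\le2\chi(p)$, and so $\{N(x)>n\}$ is negligible.

Similarly, cutting the path at all of its new edges gives
\[
\EE\sum_{x\in\Cl_p,\,N(x)\le n}\exp(\pm x_1/\xi(q))\le\sum_{k\le n}2\chi(q)\big(Cs\chi(q)\big)^k\lesssim_K\chi(q).
\]
So $\{|x_1|>\rho\}$ is negligible if $\rho/\xi(q)$ is large enough in terms of $K$. With lemma \ref{lem:restart} this proves clause (i).

\textit{Step II.} We turn to clause (ii). Call a blob $A$ \emph{large} if $|A|\ge\alpha\eps^{-2}$. Let $z(A)$ be the smallest median of the first coordinates of its vertices. Call a vertex $y$ \emph{good} if its blob $A$ is large and $|y_1-z(A)|\le r$, and \emph{bad} otherwise.

If $|z(\Cl_q)|>r$ then at least half of the vertices $x\in\Cl_q$ have $|x_1|>r$. So lemma \ref{lem:apriori}(i) and \eqref{eq:tail} give
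\[
\EE(|\Cl_q|;0\text{ is bad})\lesssim\sqrt\alpha/\eps+\chi(q)\exp(-\log^2K)\lesssim K^{-5}\chi(q).
\]

We claim that it is negligible for the path to enter or leave some blob at a bad vertex. Here 0 counts as an entrance and $x$ as an exit. Suppose the path enters the blob $A$ at $y$ and leaves it at $y'$. The part of the path before $y$ and the part after $y'$ are disjoint. Each is either trivial or consists of a new edge in $\partial A$ and an open path avoiding $A$. Conditioning on $A$ and using BK, we see that the mass in question is at most
\[
\big(1+|\Nl|s\chi(p)\big)^2\,\EE\big|\{y'\in\Cl_q:0\text{ or }y'\text{ is bad}\}\big|.
\]
By mass transport this is $\lesssim K^2\,\EE(|\Cl_q|;0\text{ is bad})\lesssim K^{-3}\chi(q)$, which proves the claim.

\textit{Step III.} We now introduce the branching process. For distinct large blobs $A,A'$ let $P(A,A')$ be $s$ times the number of edges between them, and let $P(A,A)=0$. Write $A\lr A'$ if they are in the same $p$-cluster. Define
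\begin{gather*}
\Psi(A)\coloneqq\EE\big(|\Cl_p(A)|\bigm|\omega_q\big),\\
\Delta(A)\coloneqq\sum_{A'}P(A,A')\,\EE\big(|\Cl_p(A)|;A\lr A'\bigm|\omega_q\big).
\end{gather*}
We claim that
\begin{equation}\label{eq:super}
\sum_{A'}P(A,A')\Psi(A')\le\Psi(A)+\Delta(A).
\end{equation}
To see this, split $\Psi(A')$ according to whether $A\lr A'$. The part where this holds gives $\Delta(A)$. For the other part, let $f\in\partial A$ and let $x$ be a vertex. Let $E_f$ be the event that $f$ is new and that, after $f$ is deleted, $f^+$ is connected to $x$ but not to $A$. For a fixed $x$ the events $E_f$ are disjoint, and each of them implies $x\in\Cl_p(A)$. Further,
\[
\PP(E_f\mid\omega_q)\ge s\,\PP(x\lr f^+,\,f^+\nlr A\mid\omega_q).
\]
Summing over $f$ and $x$ proves \eqref{eq:super}.

Call a large blob \emph{defective} if $\Delta(A)>\Psi(A)/n$.

\textit{Step IV.} In this step we show that, if $\eta(K)$ is small enough, it is negligible for $\Cl_p$ to contain a defective blob. For $e\sim0$ let $D_e$ be the event that $\Cl_q(0)$ and $\Cl_q(e)$ are distinct and large, and let $\Ml_e=D_e\cap\{e\in\Cl_p\}$. Since $\Psi(A)\ge|A|$, Markov's inequality and mass transport give
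\begin{equation}\label{eq:defective}
\PP(\Cl_q\text{ is defective})\le n\,\EE\Big(\frac{\Delta(\Cl_q)}{|\Cl_q|};\Cl_q\text{ is large}\Big)=ns\sum_{e\sim0}\EE(|\Cl_p|;\Ml_e).
\end{equation}

On $\Ml_e$ the two clusters merge at some parameter $t\in(q,p]$. Just before this happens they merge at rate $T_t/(1-t)$, and both have size at least $\alpha\eps^{-2}\ge K^{-12}\eps_t^{-2}$. Therefore
\[
\PP(\Ml_e)\lesssim\int_q^p\eps_t\,G(t,K^{-12})\,dt\le\eps^2\,\Gamma(q).
\]

Next, condition on the two blobs. Let $B$ be their union, so that $|B|\ge\alpha\eps^{-2}$ on $D_e$. The set $\Cl_p\setminus B$ is covered by the clusters $\Cl_p^B(f^+)$ with $f\in\partial B$ new. Expand the square of the sum of the sizes of the distinct such clusters, and use \eqref{eq:tree}. We find that the conditional expectation of $|\Cl_p|^2$ is
\[
\lesssim|B|^2+s|B|\,\EE|\Cl_p|^2+\big(s|B|\chi(p)\big)^2\lesssim_K|B|^2 .
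\]
Given one of the blobs, the other is dominated by an unconditioned one. So, by \eqref{eq:tree} and lemma \ref{lem:apriori}(i),
\[
\EE(|\Cl_p|^2;D_e)\lesssim_K\EE|\Cl_q|^2\cdot\PP(\Cl_q\text{ is large})\lesssim_K\eps^{-2}.
\]
Applying Cauchy--Schwarz in \eqref{eq:defective} now gives
\[
\PP(\Cl_q\text{ is defective})\lesssim_K\eps\,\Gamma(q)^{1/2}.
\]

A defective blob has at least $\alpha\eps^{-2}$ vertices. Hence, by mass transport, Cauchy--Schwarz and \eqref{eq:tree},
\begin{align*}
\EE(|\Cl_p|;\Cl_p\text{ contains a defective blob})
&\le\frac{\eps^2}\alpha\,\EE(|\Cl_p|^2;\Cl_q\text{ is defective})\\
&\lesssim_K\eps^2\cdot\eps^{-7/2}\cdot\eps^{1/2}\,\Gamma(q)^{1/4}\\
&\lesssim_K\chi(p)\,\Gamma(q)^{1/4}.
\end{align*}
We choose $\eta(K)$ so that this is at most $K^{-3}\chi(p)$ whenever $\Gamma(q)\le\eta(K)$.

\textit{Step V.} We are left with the vertices $x$ for which $N(x)\le n$, the path visits only large non-defective blobs, and it enters and leaves each of them at good vertices. Call such $x$ \emph{regular}. Along the path of a regular vertex, the values of $z$ on consecutive blobs differ by at most $2r+\ell\le3r$.

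Let $Q(A,A')=P(A,A')$ if $A$ and $A'$ are large, non-defective and satisfy $|z(A)-z(A')|\le3r$. For all other pairs of blobs let $Q(A,A')=0$. Then $Q$ is symmetric, and \eqref{eq:super} gives $Q\Psi\le(1+\frac1n)\Psi$. We bound its powers by the method of Davies \cite{Dav}.

Let $m=1/(3r\sqrt n)$ and $Q_m(A,A')=Q(A,A')\exp\big(m(z(A')-z(A))\big)$. Let $\phi\ge0$ be a finitely supported function on blobs. We have
\[
2\phi(A)\phi(A')\le\phi(A)^2\frac{\Psi(A')}{\Psi(A)}+\phi(A')^2\frac{\Psi(A)}{\Psi(A')},
\]
so $\langle\phi,Q\phi\rangle\le(1+\frac1n)\|\phi\|_2^2$. Since $Q$ is symmetric, the exponential in $\langle\phi,Q_m\phi\rangle$ may be replaced by a hyperbolic cosine. Thus
\[
\langle\phi,Q_m\phi\rangle\le\cosh(3mr)\,\langle\phi,Q\phi\rangle\le\Big(1+\frac1n\Big)^2\|\phi\|_2^2 .
\]

Let $\zeta=1-\frac3n$, so that $\zeta(1+\frac1n)^2\le1-\frac1n$ and $\zeta^n\ge c$. Let $S$ be a box, let $v(A)=|A\cap S|$ and let $\phi=\sum_{k\le n}(\zeta Q_m)^kv$. Then $\phi\le v+\zeta Q_m\phi$ pointwise. Taking the inner product with $\phi$ gives
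\[
\|\phi\|_2^2\le\|\phi\|_2\|v\|_2+\Big(1-\frac1n\Big)\|\phi\|_2^2,
\]
that is, $\|\phi\|_2\le n\|v\|_2$. Therefore
\[
\sum_{k\le n}\langle v,Q_m^kv\rangle\lesssim n\|v\|_2^2\le n\sum_{x\in S}|\Cl_q(x)|.
\]
Take expectations, divide by $|S|$ and let $S\uparrow\ZZ^d$. By translation invariance and Fatou's lemma,
\begin{equation}\label{eq:davies}
\sum_x\sum_{k\le n}\EE\,Q_m^k\big(\Cl_q(0),\Cl_q(x)\big)\lesssim n\chi(q).
\end{equation}

Given $\omega_q$, the probability that a fixed sequence of distinct large blobs is joined up by new edges is at most the product of the corresponding values of $P$. If $x$ is regular and $x_1>\rho$, then $z(\Cl_q(x))-z(\Cl_q(0))>\rho-2r$. So \eqref{eq:davies}, together with the same bound for $-m$, shows that the mass of regular vertices with $|x_1|>\rho$ is
\[
\lesssim n\chi(q)\exp(-m(\rho-2r)).
\]
For $\rho=r\sqrt n\log^2K$ this is negligible. Combining this with steps I, II and IV, we see that $\{|x_1|>\rho\}$ is negligible. Since $\rho\lesssim\sqrt K(\log K)^5\xi(q)$, clause (ii) follows from lemma \ref{lem:restart}.
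\end{proof}

\begin{proof}[Proof of theorem \ref{thm:xi}]
Fix a large $K$ and let $q_k=p(1+k\log K)$. By theorem \ref{thm:touch}, the set of $k$ with $\Gamma(q_k)>\eta(K)$ has density zero. We use clause (i) of lemma \ref{lem:window} for these $k$ and clause (ii) for all the others. This gives
\[
\limsup_{k\to\infty}\frac{\log\xi(q_k)}{\log(1/\eps_{q_k})}\le\frac12+\frac{\log(C\log^5K)}{\log K}.
\]
For $p\in[q_{k-1},q_k]$ we have $\tau_p\le\tau_{q_k}$ and $\chi(q_k)\lesssim_K\chi(p)$. So \eqref{eq:jensen} gives $\xi(p)\lesssim_K\xi(q_k)$, and the same bound on the $\limsup$ holds as $p\uparrow p_c$. Letting $K\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Suppose that one of the three assertions fails. Then \eqref{eq:MF} holds for some $W$. This is immediate for the first assertion, follows from Hutchcroft's theorem for the second, and is the theorem of Aizenman and Newman \cite{AN} for the third.

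By \eqref{eq:tail}, applied to each coordinate, the box of radius $C\xi(p)$ carries at least half of the sum $\sum_x\tau_p(x)$. Lemma \ref{lem:apriori}(ii) and theorem \ref{thm:xi} then give
\[
\frac1{\eps_p}\lesssim\chi(p)\lesssim\xi(p)^{d/3}\le\eps_p^{-d/6-o(1)} .
\]
Letting $p\uparrow p_c$ we get $d\ge6$, a contradiction.
\end{proof}

\section{Miscellanea}\label{sec:misc}

\subsection{The two-point function}
By Young's inequality $\nabla\le\|\tau\|_{3/2}^3$. So theorem \ref{thm:main} implies that
\[
\sum_x\tau(x)^{3/2}=\infty\qquad\text{for }d\le5 .
\]
In particular a bound $\tau(x)\le C|x|^{2-d-\eta}$ is possible only if $\eta\le2-\frac13d$. This is $\frac23$ for $d=4$ and $\frac13$ for $d=5$, compared with the classical $\eta\le1$.

\subsection{Dimension six}
For $d=6$ our argument shows only that \eqref{eq:MF} would force $\xi(p)=(p_c-p)^{-1/2+o(1)}$, which is no contradiction. The exponents are expected to take their mean-field values there, but with logarithmic corrections. Detecting these would need a version of theorem \ref{thm:xi} with a much smaller error.

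\begin{quest}
Does \eqref{eq:MF} fail for $d=6$?
\end{quest}

\subsection{A gain of a power}
The numbers $L_i$ in the proof of theorem \ref{thm:touch} grow very quickly, so the proof gives no useful rate in theorem \ref{thm:main}. In particular it does not exclude that $(p_c-p)\chi(p)$ is unbounded but smaller than every power of $1/(p_c-p)$.

\begin{quest}
Let $3\le d\le5$. Is there a $c>0$ such that $\chi(p)\ge(p_c-p)^{-1-c}$ for all $p<p_c$ sufficiently close to $p_c$?
\end{quest}

\end{document}
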